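# Fully Dynamic DFS Tree in Directed Graphs in Subquadratic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

A depth first search (DFS) tree of a directed graph with $n$ vertices and $m$ edges can be computed in $O(n+m)$ time, which is quadratic for dense graphs. We study how to maintain such a tree while edges are inserted and deleted, and prove the following.

> There is a constant $\delta>0$ and a Monte Carlo algorithm that reports a DFS tree of an arbitrary directed graph after each edge insertion or deletion in $O(n^{2-\delta})$ worst case time, against an oblivious adversary.

To our knowledge, no such bound was known for general directed graphs, even amortized and even for insertions alone or deletions alone. The algorithm combines algebraic path counting, a decomposition into cycles of moderate length and an almost acyclic remainder, and a traversal that takes random detours.

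## 1 Introduction

Since the work of Tarjan [Tar72], DFS has been the standard tool for finding strongly connected components, topological orders and dominators. All of these are problems on directed graphs.

In the dynamic setting the graph changes by one edge at a time, and we want to update the solution faster than we could recompute it. For dense directed graphs, subquadratic update time has been achieved for reachability [San04] and for strongly connected components [KMS22]. Progress on DFS itself has been confined to undirected and acyclic graphs. ***Can a DFS tree of a general directed graph be maintained in truly subquadratic time per update?*** We show that it can.

### 1.1 Previous works on dynamic DFS

For undirected graphs, Baswana, Chaudhury, Choudhary and Khan [BCCK16] obtained $O(\sqrt{mn}\log^{2.5}n)$ worst case update time, later improved to $O(\sqrt{mn\log n})$ [BGT19]. Chen, Duan, Wang, Zhang and Zhang [CDWZZ18] handle insertions in $O(n)$ time.

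For acyclic graphs, the total time is $O(mn)$ under insertions [FGN97] and expected $O(mn\log n)$ under deletions [BC15]. For general directed graphs, Baswana, Goel and Khan [BGK18] point out that no $o(m^2)$ total time is known even for insertions. Yang et al. [YWQ+19] give a fully dynamic algorithm that is fast in practice, without a subquadratic guarantee.

The closest result is by Karczmarz, Mukherjee and Sankowski [KMS22]. They report a single source reachability tree in $O(n^{1.765})$ amortized time against an oblivious adversary, and in $n^{11/6+o(1)}$ against an adaptive one. Their trees need not be DFS trees. The additional difficulty in DFS is that it depends on reachability *avoiding the stack*. The stack can hold $\Theta(n)$ vertices, which is too many for an algebraic data structure to delete.

### 1.2 Our results

We write $G+U$ for the graph obtained from $G$ by a set $U$ of edge insertions and deletions.

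**Theorem 1.1.** There is a constant $\delta>0$ with the following property. A directed graph $G$ can be preprocessed in $O(n^{2.375})$ time so that, given a root $r$ and a set $U$ of at most $n^{0.38}$ updates, a DFS tree of $G+U$ from $r$ can be reported in $O(n^{2-\delta})$ time. The answer is correct with high probability if $r$ and $U$ are independent of the random choices.

**Corollary 1.2 (Fully dynamic DFS tree).** For some constant $\delta>0$, a DFS tree of a directed graph can be maintained with high probability under an oblivious sequence of edge insertions and deletions in $O(n^{2-\delta})$ worst case time per update.

Adding a root with an edge to every vertex gives a DFS forest. Our $\delta$ is very small and we do not optimize it, so the result beats recomputation only on very dense graphs. A DFS tree determines reachability from its root. Hence no combinatorial algorithm achieves such a bound under the Boolean matrix multiplication conjecture [AV14].

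### 1.3 Organization of the paper

Section 2 collects notation and tools. Section 3 describes the algorithm for a batch of updates. It first builds a *skeleton*, and postpones *dead* vertices, whose exploration cannot affect the skeleton. It then inserts the dead vertices. Section 4 implements the queries of both stages. In the first stage, most stack vertices need not be deleted from the path counts, because walks through them lead to nothing new. In the second, random detours ensure that such walks produce only a few misleading edges, which we can list. Section 5 constructs the decomposition used by both stages.

## 2 Preliminaries

Let $\varepsilon>0$ be a sufficiently small constant and let $n$ be large. We use the following notation.

- $K=\lceil n^\varepsilon\rceil$, $\ell=\lceil n^{0.31}\rceil$ and $h=\lceil n^{0.305}\rceil$.
- $\tilde O(\cdot)$ hides a factor $n^{o(1)}$.
- $\hat O(\cdot)$ hides a factor $K^{O(1)}n^{o(1)}$, where the exponent of $K$ does not depend on $\varepsilon$.

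A DFS is a sequence of stack operations. Each push follows an edge from the top vertex to an unvisited vertex, and a vertex is popped only when all its out-neighbours are visited.

The first lemma is a weak form of the tree partition of Duan and Zhang [DZ16]. As in [CDWZZ18], we use it to charge an expensive query to marked vertices only. The next two lemmas are standard; see [LR99] and [ES81].

**Lemma 2.1 (Tree partition).** In a rooted forest, one can mark at most a $1/K$ fraction of the vertices so that every vertex is fewer than $K$ edges below a marked vertex or a root.

*Proof.* Mark the smallest class of depths modulo $K$. ∎

**Lemma 2.2 (Ball growing).** Let $B_j$ be the set of vertices within distance $j$ from a given vertex, and let $d\ge\log n$. For some $j\le d$, the *rim* $B_{j+1}\setminus B_j$ has at most $|B_j|\log n/d$ vertices.

*Proof.* Otherwise $|B_d|>(1+\log n/d)^d\ge n$. ∎

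To *grow a ball* with parameter $d$ means to find the first such $B_j$ by BFS.

**Lemma 2.3 (Bounded search).** Consider a graph with $m$ edges in which a set of usable vertices and a set of targets both only shrink. A query $p$ asks for a path of at most $K$ edges from $p$ to a target, whose vertices after $p$ are usable. Any $Q$ queries take $O(K(m+n+Q))$ time.

*Proof.* Search recursively on pairs (vertex, remaining length), with one adjacency pointer per pair. A pair that fails once fails forever, so pointers only advance. Shortcut the walk found to a path. ∎

**Lemma 2.4 (Matrix multiplication [ADV+25, Cop82, LG12]).** Over any field, two $n\times n$ matrices can be multiplied in $O(n^{2.372})$ operations. For $a,b\ge n^{0.9}$, an $n^{0.1}\times a$ matrix and an $a\times b$ matrix can be multiplied in $\tilde O(ab)$ operations.

For an acyclic graph of depth $\Delta$, let $T[u,v]$ be the number of paths from $u$ to $v$, including the trivial path. Let $T_Z$ count the paths that avoid a set $Z$ of nodes.

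**Lemma 2.5 (Deleting nodes).** We have $T_Z=T-T[\cdot,Z]\,T[Z,Z]^{-1}\,T[Z,\cdot]$, where $T[Z,Z]^{-1}=\sum_{i=0}^{\Delta}(I-T[Z,Z])^i$.

*Proof.* Let $M[u,z]$ count the paths from $u$ that meet $Z$ only at their last node $z$. Splitting paths at their first node in $Z$ gives $T-T_Z=M\,T[Z,\cdot]$ and $T[\cdot,Z]=M\,T[Z,Z]$. Also $(I-T[Z,Z])^{\Delta+1}=0$. ∎

We analyse the algorithm with exact counts, but run it modulo a random prime of $\Theta(\log n)$ bits, following King and Sagert [KS02]. We never divide, and we only test whether counts are zero. Each count has $\hat O(1)$ bits, and the exact run is independent of the prime. So the two runs agree with high probability.

## 3 Handling batch updates

### 3.1 Units and slabs

The following lemma is proved in Section 5. Cycles are useful because a DFS can traverse a whole cycle wherever it enters, as in the parallel algorithm of Aggarwal, Anderson and Kao [AAK90].

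**Lemma 3.1.** In $\hat O(n^{2.31})$ time, with high probability, the vertices can be partitioned into

- $\hat O(n^{0.69})$ *units*, each a single vertex or a directed cycle of at most $7\ell$ vertices, and
- *slabs* $R_1,\dots,R_q$ with $q=O(K^2)$ and $|R_i|\le n/K^2$, such that no edge leads from a slab to an earlier slab.

Number the vertices so that the slabs are consecutive intervals, in order, and each cycle is an interval in cyclic order. An edge is *near* if both ends lie in one slab, and *far* otherwise. There are $O(n^2/K^2)$ near edges.

We build an acyclic graph $\Lambda$, and speak of its *nodes* and *arcs*. Every vertex $v$ has nodes $v^+$ and $v^-$. A slab vertex also has nodes $v^{\rm out}$ and $(v,a)$ for $0\le a\le K$, with arcs $(v,a)\to v^{\rm out}$. An edge $(u,v)$ of $G$ gives the following arcs, whenever the nodes exist:

- $u^+\to(v,0)$ and $u^{\rm out}\to v^-$;
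- $(u,a)\to(v,a+1)$, if the edge is near;
- $u^{\rm out}\to(v,0)$, if the edge is far.

Thus $\Lambda$ has $O(nK)$ nodes and depth $\Delta=O(K^3)$.

Given $r$ and $U$, we turn $r$ and all endpoints of updated edges into single vertex units. A cycle that contains one of them is dissolved into single vertices. A slab vertex among them leaves its slab, and its nodes $(v,a)$ and $v^{\rm out}$ are deleted. There are still $\hat O(n^{0.69})$ units, and every updated edge now joins two units.

From now on, units, slabs, and near and far edges refer to this new partition of $G+U$. Let $R$ be the union of the slabs. Put $\mathrm{in}(v)=(v,0)$ for $v\in R$, and $\mathrm{in}(v)=v^-$ otherwise.

A *short path* has at most $K$ edges, all of them near, and may be trivial. A condition on the vertices that a path goes *through* applies to all of them except the first.

### 3.2 Building the skeleton

Every vertex starts *free*. It may later join the *skeleton* by being pushed, or, if it lies in $R$, be declared *dead*. We maintain a growing set $C\subseteq R$ and a growing set $F\subseteq R$ of skeleton vertices. The nodes $(v,a)$ with $v\in F$ are deleted from $\Lambda$. A vertex $p\in R$ is *sealed* if every short path from $p$ through free vertices ends in $C$. The invariants are these.

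- **(I1)** No popped or dead vertex has a free out-neighbour.
- **(I2)** No vertex of $C$ has a far edge to a free vertex.
- **(I3)** Every skeleton vertex in $R\setminus F$, except possibly the top of the stack, is sealed.

If $g$ lies in a unit, we regard all slabs as later than $g$. An *output* of a vertex $g$ is a free vertex $y$, in a unit or in a slab later than $g$, such that $(g,y)$ is an edge or $g^+$ reaches $\mathrm{in}(y)$ in $\Lambda$. A free vertex is *large* if the set it reaches through free vertices, itself included, contains a unit vertex or has at least $\ell$ vertices.

The algorithm uses one query, Probe$(g)$. In slabs later than $g$, the query may declare vertices dead and enlarge $C$, subject to the invariants. It then either *passes*, in which case $g$ has no output, or *fails* and returns a large output of $g$.

```
Algorithm Skeleton
  push r
  while the stack is not empty:
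      p := the top vertex
      if p lies in a unit:
          Probe(p); record Offer(p); pop p
      else:
          Seal(p)
          if a short path through non-skeleton vertices
                  leads from p to an unrevealed vertex z:
              reveal z
              with probability K^(-9), take a detour along this path
          else if p has a near out-neighbour u not yet scanned from p:
              if u is free, push u; if u is dead, record Call(p,u)
          else:
              record Offer(p); pop p

Procedure Seal(p)
  while a short path through free vertices leads from p out of C:
      let π be this path up to its first vertex g outside C
      Probe(g); Grow(g)
```

Grow$(g)$ grows a ball from $g$ with parameter $K$, along near edges through free vertices outside $C$, and adds the ball to $C$. Since $g$ has no output, this preserves (I2). A vertex is popped only after its probe has passed, or after it is sealed and scanned. This preserves (I1). Calls and offers are only recorded in this stage.

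**Detours.** Let the path be $p=z_0,\dots,z_j=z$. By (I1), there is an $i$ such that $z_1,\dots,z_i$ are free and the later vertices are dead. Push $z_1,\dots,z_i$ in turn, running Seal after each push. Then record Offer$(z)$ if $i=j$, and Call$(z_i,z_{i+1})$ otherwise.

**Jumps.** If a probe fails with output $y$, we abandon the current iteration, including any detour, and *jump*. Let $p$ be the top vertex and $\pi$ the path from $p$ to the probed vertex $g$; it is trivial if $p$ lies in a unit. Take a walk that makes $y$ an output of $g$ and is simple after its last vertex on $\pi$. We push the vertices of $\pi$ after $p$ up to that vertex, and then the rest of the walk. If $y$ lies on a unit cycle, we also push the rest of the cycle. Finally, $p$ and the pushed vertices are added to $F$ if they lie in $R$. All other pushes start from a sealed vertex, so (I3) holds.

The next lemma shows that a jump pushes only free vertices.

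**Lemma 3.2.** Consider a path in $\Lambda$ from $g^+$ to $\mathrm{in}(y)$, where $y$ is free. If the corresponding walk has an inner vertex that is not free, then the last such vertex is the top of the stack.

*Proof.* Let $u$ be that vertex. It has a free out-neighbour, so it is a skeleton vertex. It lies in $R\setminus F$ because the path uses a node $(u,a)$. From $u$ the walk takes at most $K$ near edges through free vertices, and then a far edge to a free vertex. By (I2), $u$ is not sealed. Now apply (I3). ∎

**Lemma 3.3.** There are $\hat O(n^{0.69})$ jumps. Hence $|F|=\hat O(n^{0.69})$.

*Proof.* Call a jump to $y$ *terminal* if $y$ lies in a unit, or if $y$ is popped before the next jump. Each unit is entered at most once. Consider a terminal jump to $y\in R$. The other vertices pushed by it lie in earlier slabs. By (I1), everything that $y$ reached through free vertices has ceased to be free when $y$ is popped. No unit was entered meanwhile and $y$ was large, so at least $\ell$ vertices ceased to be free. There are at most $n/\ell$ such jumps.

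If a jump to $y$ is not terminal, the next jump starts in the slab of $y$ and ends in a later slab or a unit. So one of any $q+1$ consecutive jumps is terminal. Each jump adds $O(\Delta)$ vertices to $F$. ∎

### 3.3 Inserting the dead vertices

Algorithm Complete replays the pushes and pops of Skeleton, and executes each recorded operation at its place.

- Offer$(x)$ executes Call$(x,y)$ for every far out-neighbour $y$ of $x$, in decreasing order of vertex number.
- Call$(x,u)$ does nothing unless $u$ is dead and unvisited. In that case it pushes $u$ and runs the loop of Skeleton until $u$ is popped.

This inner loop omits Seal and executes its offers immediately. It treats the unvisited dead vertices as free, and all other vertices as skeleton vertices. Complete keeps its own set of revealed vertices, initially empty, and tosses new coins.

**Theorem 3.4.** Complete performs a DFS of $G+U$ from $r$.

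*Proof.* Calls never push skeleton vertices, so every push is legal. When a skeleton vertex makes an offer, its far out-neighbours are not free, by (I2) or by its probe. Together with (I1), this shows inductively that a dead vertex is visited only after the moment at which it died. So when any vertex is popped, each of its out-neighbours has already joined the skeleton or is dead. The dead ones were visited by its near scan or by its final offer. ∎

We will use the following consequence.

> **(∗)** Suppose Call$(x,u)$ returns, $u$ is dead, and $x$ is a skeleton vertex or lies in an earlier slab than $u$. Then every vertex that $u$ reaches through dead vertices has been popped.

Indeed, $u$ is visited, none of these vertices is on the stack, and popped vertices have only visited out-neighbours.

It remains to bound the running time.

**Lemma 3.5.** After $\hat O(n^{2.372})$ preprocessing time, Skeleton and Complete can be carried out in $\tilde O(n^2/K)+\hat O(n^{1.997})$ time with high probability.

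*Proof of Theorem 1.1.* Combine Lemma 3.1, Theorem 3.4 and Lemma 3.5, with $\varepsilon$ small enough. A computation that exceeds its time bound is stopped and counts as an error. A query does not modify the preprocessed data. ∎

## 4 Dealing with the queries

Before proving Lemma 3.5, we derive the corollary by overlapping rebuilds, as in [BCCK16].

*Proof of Corollary 1.2.* Divide the updates into phases of length $\lfloor n^{0.38}/2\rfloor$. During each phase, preprocess the graph as it was at the start of that phase, spreading the work evenly. Use the result during the next phase; the initial structure also serves the first phase. Each update costs $O(n^{1.995})$ rebuilding time and one query of Theorem 1.1. ∎

Let $A$ be the adjacency matrix of $\Lambda$ before any deletion, and $T$ its matrix of path counts. We call the nodes $v^+$ and $v^{\rm out}$ *exit nodes*. The *short row* of a node $u$ consists of $T[u,\cdot]$ on the exit nodes and $(TA)[u,\cdot]$ on the nodes $(v,0)$. It has $O(n)$ entries. In each out-list, the nodes $(v,0)$ are consecutive and sorted by vertex number. We precompute:

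1. $T$ and $TA$;
2. the prefix sums of their rows $v^+$ along each unit cycle;
3. the prefix sums of their rows along each out-list, at every multiple of $\lceil n/K^{40}\rceil$.

These are matrix products of dimension $\hat O(n)$, so they take $\hat O(n^{2.372})$ time.

### 4.1 Counting paths under deletions

The next lemma uses the lazy low rank updates of [DI05, San04].

**Lemma 4.1.** The deletions from $\Lambda$ in Skeleton, and the changes to the set of free vertices, can be processed in $\hat O(n^{1.997})$ total time so that the following holds. Suppose we are given a set $H$ of $\hat O(\ell)$ nodes, and the sum of their rows of $T$ on the nodes $\mathrm{in}(v)$. After $\hat O(n^{1.3})$ time, we can test in $\hat O(n^{0.69})$ time whether $H$ reaches a given node. We can also list the free vertices $y$ of a given slab, or of the units, for which $H$ reaches $\mathrm{in}(y)$, in $\hat O(n^{0.69})$ time each.

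*Proof.* In total $f=\hat O(n^{0.69})$ nodes are deleted. Write the deleted set as $Z\cup B$, where $B$ holds at most $n^{0.61}$ recent deletions. We maintain $T_Z=T-PQ$, where $P$ has $|Z|$ columns. We also maintain $T_Z[B,B]$, at a cost of $O(f|B|)=\hat O(n^{1.3})$ per deletion.

When $B$ is full, we compute $T_Z[\cdot,B]$ and $T_Z[B,\cdot]$, extend $P$ and $Q$ by Lemma 2.5, and move $B$ into $Z$. With square blocks of side $n^{0.61}$, this takes
$$\hat O\big(n^{0.39+0.08+0.61\cdot2.372}\big)=\hat O(n^{1.917})$$
time. It happens $\hat O(n^{0.08})$ times.

For a query, compute $c=1_HT_Z[\cdot,B]\,T_Z[B,B]^{-1}$. The vector of path counts from $H$ is
$$1_HT-c\,T[B,\cdot]-\big(1_HP-c\,P[B,\cdot]\big)Q.$$
All coefficients are found in $\hat O(n^{1.3})$ time, and then one entry costs $\hat O(f)$.

For listing, put a balanced binary tree on each slab and one on the unit vertices. For every row of $Q$ and of $T[B,\cdot]$, maintain the subtree sums over the nodes $\mathrm{in}(y)$ with $y$ free. This costs $\hat O(nf)$ in total. Build the same sums for $1_HT$ during the query. Since counts are nonnegative, it suffices to descend into the subtrees with nonzero total. ∎

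**Finding the walk of a jump.** We use Seidel's witness sampling [Sei95]. During preprocessing, for each node and each rate $2^{-i}$ with $i=O(\log n)$, sample $O(\log n)$ subsets of its in-neighbours. For each subset, add a sink with arcs from its members. For each bit position, add another sink with arcs from the members whose index has that bit set. This adds $\hat O(n)$ nodes to $\Lambda$. If a subset has exactly one member reachable from $g^+$, its sinks spell out that member, which we then verify.

If $(g,y)$ is an edge, there is nothing to find. Otherwise we trace back from $\mathrm{in}(y)$. From $v^{\rm out}$ we move to the reachable node $(v,a)$ with least $a$. Predecessors along near edges then also have least $a$, so no vertex repeats. We stop upon reaching a vertex of $\pi$.

The samples of a node are consulted only when its vertex is about to be pushed, and so at most once per run. They are therefore independent of the set of reachable in-neighbours, and each step succeeds with high probability. A jump takes $\hat O(n^{1.3})$ time.

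### 4.2 Answering the probes

We cannot afford one query of Lemma 4.1 per probe, so we answer probes in groups.

**Testing a group.** Let $H$ be a set of at most $h$ vertices of one slab, or a set of consecutive vertices of one unit. Test$(H)$ either passes and leaves no vertex of $H$ with an output, or fails and returns a large output of a vertex of $H$. It works with a set of *hubs*, initially $H$. A *trial* in a later slab $R_j$ has two steps.

1. List up to $\ell$ outputs in $R_j$ of the current hubs. Take them one at a time, and add to a set $X$ the output and all that it reaches by near edges through free vertices. Stop when $|X|\ge\ell$ or the list is exhausted. If one output alone would add $\ell$ vertices, the test fails.
2. While $X\not\subseteq C$ and the trial has fewer than $h$ hubs, choose $x\in X\setminus C$ that is a taken output or a near out-neighbour of $X\cap C$. If $x$ is not a taken output, make it a hub of the trial. Run Grow$(x)$ tentatively.

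The trial is *full* if $|X|\ge\ell$ or it has $h$ hubs. We keep linked lists of free near out-neighbours. A trial then takes $O(\ell^2)$ time apart from the query, because $|X|<2\ell$.

Start with $j$ as the first slab later than $H$, and repeat the following.

- Run trials in $R_j,\dots,R_q$ in order. If a hub has an output in a unit, fail.
- Reset $j$ to the last slab whose pending trial is full, or to the first slab later than $H$ if there is none.
- *Commit* the trials in $R_j,\dots,R_q$. That is, keep their additions to $C$, declare $X$ dead if $X\subseteq C$, and drop their hubs. If no trial was full, pass.

On failure, the pending trials are undone.

A commit preserves the invariants. Suppose a vertex of a ball grown from $x$ has a far edge to a free vertex $w$. Then $w$ is an output of the hub $x$, or of the hub that has $x$ as an output, since the ball has radius at most $K$. So $w$ is not in a unit, and it lies in a slab after $R_j$. The trial there is not full, so $w$ dies in this commit. This proves (I2). Each $X$ is closed under near edges to free vertices, which gives (I1). If no trial is full, all outputs of $H$ die.

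If the test fails, some hub has a large output. A hub outside $H$ reaches its outputs through free vertices, by Lemma 3.2. It is itself reached through free vertices from an output of an earlier hub, so that output is large too. By binary search over the hubs, repeated at most $q+1$ times, we find a large output of a vertex of $H$ in $\hat O(nh)$ time.

**Grouping the probes.** We run Skeleton in *rounds*, assuming that all probes pass and logging all changes. We charge $n$ extra time units for each coin toss and each probe of a slab vertex. A round ends when its charged time reaches $nh$, or when a pop leaves the current slab or unit. We then test the list $H$ of vertices probed in the round.

The round changes only its own slab or unit, and the test changes only later slabs. We may therefore date the changes made by the test at the first probe of the round. If the test passes, the round was a valid execution. Only changes that become permanent are passed to Lemma 4.1.

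If the test fails, we test the first half of the list. We continue with that half if it fails, and with the second half otherwise, until one vertex $g$ remains. All probes before that of $g$ have now passed. We undo the round back to the probe of $g$, and answer it by Test$(\{g\})$. If this fails, we jump. If it passes, every vertex of the last failing list has passed. The large output of that list has then died, and by (I1) at least $\ell$ vertices died with it. Hence only $\hat O(n^{0.69})$ rounds fail.

**Running time.** By Lemma 2.3, the steps that are not undone take $O(n^2/K)$ time, and their charged time is $O(n^2)$. A pop leaves a slab or unit only along an edge pushed by a jump. So there are $\hat O(n/h)=\hat O(n^{0.695})$ rounds and tests. The undone steps take $\hat O(n^{1.995})$ time and contain $\hat O(n^{0.995})$ coin tosses.

Every iteration of a test, except its last, commits a full trial. This kills $\ell$ vertices or adds $h$ vertices to $C$. So there are $\hat O(n^{0.695})$ trials, and their queries cost $\hat O(n^{1.995})$.

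We must also supply the row sums for Lemma 4.1, and check for direct edges to free units. For consecutive vertices of a unit, both take $\hat O(n)$ time, by prefix sums and by binary search in sorted adjacency lists. For a hub in $R$, both take $O(n)$ time, and we keep the sum for $H$ and for each pending trial.

A hub in $R$ whose Grow becomes permanent enters $C$. It lies in $F$, or it is a near out-neighbour of $C$ and hence on the rim of an earlier ball. By Lemma 2.2 there are $\tilde O(n/K)$ such hubs. All other uses of hubs, $\hat O(h)$ per failed round, total $\hat O(n^{0.995})$. This proves Lemma 3.5 for Skeleton.

### 4.3 Listing reachable in-neighbours

A *source list* is a sequence of nodes formed by concatenating

- $O(n/K^7)$ arbitrary nodes,
- $\hat O(n^{0.69})$ sequences of total length $O(n)$ whose prefix sums of short rows are stored, and
- $O(q)$ intervals of out-lists.

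**Lemma 4.2.** Suppose we are given a source list, a set $Z$ of $\tilde O(n/K^7)$ nodes, and a slab $R_i$. In $\tilde O(n^2/K^4)$ time we can list, for every $y\in R_i$, the in-neighbours of $(y,0)$ that the sources reach in $\Lambda-Z$, stopping after $K^{28}$ of them.

*Proof.* Order the paths that start at the sources in $\Lambda-Z$ lexicographically, with each path before its extensions. For an initial segment $S$ of this order, let $c_S(u)$ be the number of its paths that end at $u$.

Such a segment is described by a path $x_0,\dots,x_k$. Let $\sigma$ be the sum of the indicator vectors of the sources before $x_0$ and, for each $j$, of the appropriate prefix of the out-list of $x_j$. By Lemma 2.5,
$$c_S=(\sigma-\gamma)T+\sum_j1_{x_j},\qquad \gamma=\sigma\,T[\cdot,Z]\,T[Z,Z]^{-1},$$
where $\gamma$ is supported on $Z$. To *evaluate* $S$ is to compute $c_S$ on the exit nodes and $c_SA$ on the nodes $(v,0)$.

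We first compute the prefix sums of the source list on the columns $Z$, and the sums of its short rows up to each boundary between its parts. This takes $\tilde O(n^2/K^5)$ time. Each of the $O(\Delta)$ prefixes in $\sigma$ is then a stored sum plus $O(n/K^{40})$ individual rows. We evaluate $K^{30}$ segments together. Their terms in $\sigma$ cost $O(n^2/K^7)$, and their terms in $\gamma$ cost $\tilde O(n^2/K^7)$ by rectangular multiplication.

Let $W$ be the set of reachable exit nodes, and let $d=\lceil2n/K^{30}\rceil$. One more path adds at most one endpoint. So for each $j\le K^{30}$ there is a segment $S_j$ whose paths end at exactly $\min(jd,|W|)$ distinct exit nodes. We find its describing path one node at a time, by binary search in the source list and then in out-lists. Doing this for all $j$ together takes $\tilde O(\Delta)$ joint evaluations. Let $W_j$ be the set of exit nodes reached by $S_j$ but not by $S_{j-1}$.

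For each $y$, go through $j=1,\dots,K^{30}$. Subtract from $(c_{S_j}A)(y,0)$ the values of $c_{S_j}$ at the in-neighbours already found. The result is nonzero exactly when $W_j$ contains an in-neighbour, and in that case we scan $W_j$. There are at most $K^{28}$ scans, so $y$ costs $O(n/K^2)$ time. ∎

### 4.4 Finding the first offers

We compute Complete one slab at a time. Suppose we know the order of all its operations on the skeleton and on $R_1,\dots,R_{i-1}$. Searches in later slabs never return to $R_i$. So the operations on the dead vertices of $R_i$ depend only on the order of the calls into $R_i$, and on their own coins.

An offer calls later slabs first. Hence the first call to $y\in R_i$ along a far edge belongs to the earliest starting offer of a far in-neighbour of $y$. Once these *first offers* are known, we merge them with the recorded calls and search $R_i$ explicitly. By Lemma 2.3 this takes $O(n^2/K)$ time over all slabs.

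After finishing a slab, we apply Lemma 2.1 to the forest of its near tree edges. We store the prefix sums of the short rows of $(v,0)$, for the marked vertices $v$ in order of visit. This also takes $O(n^2/K)$ time in total.

**The effect of detours.** Let $E$ consist of $F$ and the vertices of all paths chosen for detours. A visited slab vertex is *settled* once the loop has found no vertex to reveal from it. A vertex outside $E$ is settled before any further push, call or offer. Every near child of an unsettled vertex lies in $E$.

A *run* is either Skeleton or the part of Complete inside one slab. Just before the coin for a revealed vertex $z$ is tossed, define $D(z)$ as follows. It is the set of ends of the walks from $z$ whose first and last edges are far, and whose inner vertices lie in $R$ and outside the skeleton built so far. Let $\Sigma$ be the union of the sets $D(z')$ over the detours completed so far in this run and not undone. The reveal is *rich* if $|D(z)\setminus\Sigma|\ge K^{18}$.

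**Lemma 4.3.** With high probability, $|E|=O(n/K^8)$ and there are $O(n/K^7)$ rich reveals. Moreover, at any reveal in the final traversal, every vertex of $\Sigma$ has a far in-neighbour that has begun an offer.

*Proof.* There are $O(n)$ coin tosses, including the undone ones. So there are $O(n/K^9)$ detours with high probability, which bounds $|E|$.

A rich reveal whose detour is completed and not undone adds $K^{18}$ vertices to $\Sigma$. Over the $q+1$ runs, this happens $O(n/K^{16})$ times. Only $\hat O(n^{0.995})$ detours are abandoned or undone. So $O(n/K^{16})$ rich reveals start a detour. Richness is determined before the toss. By the Chernoff bound, applied to the successive tosses at rich reveals, there are $O(n/K^7)$ rich reveals with high probability.

Finally, consider a completed detour to $z'$. The vertex $z'$ was dead or in $C$. By (I1) and (I2), the inner vertices of the walks defining $D(z')$ were dead. The detour ended with an offer of $z'$, or with a call to a vertex that reaches $z'$ through dead vertices. By (∗), $z'$ and all those inner vertices have made an offer by the end of the detour. ∎

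**Checkpoints.** Fix the slab $R_i$ and the moment $t$ at which some known offer begins. Let $Y$ be the set of dead vertices of $R_i$ with no far in-neighbour that has begun an offer by time $t$.

**Lemma 4.4.** In $\tilde O(n^2/K^4)$ time, with high probability, we can find a subset of $Y$ that misses only $\tilde O(n/K^3)$ vertices of $Y$.

*Proof.* The words visited, settled and revealed refer to time $t$ and to the slabs before $R_i$. Sample each vertex of $R_i$ with probability $K^{-25}$. Let $Y_0$ be the set of sampled vertices in $Y$, found by checking each in $O(n)$ time. Say that a node *reaches* $Y_0$ if it reaches some $(y,0)$ with $y\in Y_0$ in $\Lambda-Z$.

Initially, $Z$ consists of the nodes deleted because of $r$ and $U$, and the nodes $(v,a)$ of visited unsettled vertices. Then, for $j=i-1,\dots,1$, we add to $Z$ every node $z^{\rm out}$ that reaches $Y_0$, where $z\in R_j$ is revealed.

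*Claim 1. Once slab $j$ is processed, no node $(v,a)$ with $v$ visited and in $R_j$ reaches $Y_0$.*

Otherwise take such a path, and let $p$ be its last visited vertex before $R_i$. Then $p$ is settled. The path continues along at most $K$ near edges through unvisited vertices to some $z$, and then uses $z^{\rm out}$. These vertices were available to the search from $p$ when $p$ became settled; if $p$ is dead, they are dead by (I1). So $z$ is revealed, and $z^{\rm out}$ was added to $Z$, a contradiction.

*Claim 2. With constant probability, $|Z|=O(n/K^7)$.*

Initially this holds because unsettled vertices lie in $E$. If $z^{\rm out}$ is added, then by Claim 1 the inner vertices of its walk to $Y_0$ are unvisited. If $z$ was revealed by Complete, they are also dead. So $D(z)$ meets $Y_0$. By Lemma 4.3, a reveal that is not rich has $|D(z)\cap Y|<K^{18}$, and so this happens with probability at most $K^{-7}$. There are $O(n/K^7)$ rich reveals. Markov's inequality gives the claim.

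We resample as soon as $Z$ becomes too large. By Lemma 2.5, each slab takes $\tilde O(n^2/K^7)$ time to process.

Now apply Lemma 4.2 with the following sources:

1. $(v,0)$, for each visited $v$ that is marked or lies in $E$;
2. $v^{\rm out}$, for each $v\in E$ before $R_i$ that has completed an offer;
3. $v^+$, for each unit vertex that has completed its offer;
4. $(u,0)$, for each $u$ before $R_i$ that has been called by an offer still in progress.

This is a source list, because the vertices in item 3 are consecutive on each cycle and at most $q+1$ offers are in progress. Let $W$ be the set of vertices that have a reachable exit node.

After a vertex completes an offer, all its far out-neighbours are visited and none lies in $Y$. By Claim 1, its node $v^{\rm out}$, or $v^+$ for a unit vertex, does not reach $Y_0$. In particular, that node was not added to $Z$. The vertices in items 1 and 4 are visited. So no source reaches $Y_0$, and no vertex of $W$ has a far edge to $Y_0$.

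With high probability, every vertex with at least $K^{25}\log^2n$ far edges to $Y$ has one to $Y_0$. Hence there are $\tilde O(nK^{25})$ far edges from $W$ to $Y$. All but $\tilde O(n/K^3)$ vertices of $Y$ therefore receive a list of fewer than $K^{28}$ in-neighbours, and such a list is complete.

*Claim 3. $W$ contains every vertex, in a unit or before $R_i$, that has completed an offer.*

By items 2 and 3, it suffices to show that every settled $v$ has a reachable node $(v,a)$. We use induction on the slabs. Go up from $v$ along near tree edges to the first vertex $u$ that is marked, lies in $E$, or is a root of the near forest. This takes fewer than $K$ edges. The vertices below $u$ are outside $E$, so they are settled. So is $u$, since near children of unsettled vertices lie in $E$. It is thus enough to reach $(u,0)$.

If $u$ is marked or in $E$, then $(u,0)$ is a source. Otherwise $u$ was called by an offer of its parent. If that offer is in progress, $(u,0)$ is again a source. If it is complete, the parent has a reachable exit node, by item 2, item 3 or induction. This proves the claim.

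We return each dead $y\in R_i$ such that its list has fewer than $K^{28}$ entries, no listed vertex has begun an offer, and no vertex with an offer in progress has a far edge to $y$. By Claim 3, these vertices lie in $Y$. ∎

**Total running time.** There are $O(n)$ known offers. Sort them by starting time and divide them into $K$ windows of $O(n/K)$ offers. Apply Lemma 4.4 at the start of the last offer of each window. Over all slabs this costs $\tilde O(qK\cdot n^2/K^4)=\tilde O(n^2/K)$.

For each dead $y\in R_i$, go through the windows in order. Skip a window if Lemma 4.4 returned $y$ for it. Otherwise scan it in $O(n/K)$ time, and stop at the first offer of a far in-neighbour. Each vertex has at most one successful scan. An unsuccessful scan corresponds to a vertex of $Y$ missed by Lemma 4.4, so there are $\tilde O(qK\cdot n/K^3)=\tilde O(n)$ of them. All scans take $\tilde O(n^2/K)$ time. This completes the proof of Lemma 3.5. ∎

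## 5 Computing the units and slabs

Put $w=\lceil10n\log n/\ell\rceil$. A *cut* of a graph on $\nu$ vertices is a partition $(A,X,B)$ with no edge from $A$ to $B$. Its *size* is $|X|$, and it is *$\alpha$-balanced* if $|A|,|B|\ge\alpha\nu$.

Cycles of roughly prescribed length are known to exist in undirected expanders [FK21] and in dense directed graphs that are far from acyclic [FKS10]. We need a version for directed graphs with weak expansion.

**Lemma 5.1.** Let $H$ have $m$ edges and $\nu$ vertices, where $n/(2K^2)\le\nu\le n$. If $H$ has no $\frac1{10}$-balanced cut of size at most $w$, then a cycle with between $\ell$ and $7\ell$ vertices can be found in $\tilde O(m+n)$ time with high probability.

*Proof.* We start with two facts, which also hold in the reversed graph.

(a) After deleting at most $\ell$ vertices, any set of at least $\nu/10$ vertices has $7\nu/8$ vertices within distance $\ell$. Otherwise the smallest of the first $\ell$ BFS layers, together with the deleted vertices, gives a forbidden cut.

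(b) Fewer than $\nu/8$ vertices have fewer than $\nu/10$ vertices within distance $\ell$. Otherwise, repeatedly grow a ball with parameter $\ell$ around a remaining such vertex, and remove the ball and its rim. Stop when the balls hold $\nu/10$ vertices. They then hold fewer than $\nu/5$, and the rims give a forbidden cut.

So by sampling we find a vertex $u$ that reaches $7\nu/8$ vertices within distance $2\ell$, and is reached from as many. Sample $\Theta(\ell\log n)$ of the latter, and let $I$ be the union of their shortest paths to $u$. Then $|I|=O(\ell^2\log n)\le w/4$. By a union bound, the following holds with high probability for every set $P$ of $\ell$ vertices and every $e\in P$: if $7\nu/8$ vertices lie within distance $2\ell$ from $e$ in $H-(P\setminus\{e\})$, then one of them is sampled.

Call the vertices outside $I$ *open*. Go through the BFS tree of depth $2\ell$ from $u$ in postorder. From each open vertex $v$, run a DFS on the open vertices other than the proper ancestors of $v$ in that tree. A popped vertex becomes *closed*. Whenever the stack $P$ has $\ell$ vertices, grow a ball with parameter $\ell$ from its top $e$, through the vertices still available to this DFS. If the ball has at least $\nu/10$ vertices, stop. Otherwise pop $e$, close the ball, and discard its rim. This takes linear time.

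An out-neighbour of a closed vertex is closed, discarded, in $I$, on the stack, or an ancestor of $v$. The last four classes hold at most $w$ vertices. If we never stopped, the number of closed vertices would at some point lie between $\nu/10$ and $\nu/5$, which gives a forbidden cut.

So we stop with a path $P$ from $v$ to $e$. By (a), $e$ reaches a sampled vertex within $2\ell$ steps while avoiding the rest of $P$. From there we go to $u$ inside $I$, and then down the tree to $v$. This walk has at most $6\ell$ edges, and its inner vertices avoid $P$. Shortcutting it and adding $P$ gives the cycle. ∎

We apply this lemma to sparse subgraphs, which we find with two known results. First, maximum flow with polynomially bounded integer capacities takes $m^{1+o(1)}$ time [CKL+22]. Second, in the cut-matching game of Khandekar, Rao and Vazirani [KRV09], a near linear time player names $\rho=O(\log^2n)$ bisections, and receives an arbitrary perfect matching across each. With high probability, the union of the matchings has at least $|S|/2$ edges leaving every set $S$ of at most half the vertices. As in [Lou10], we match in both directions.

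**Lemma 5.2.** Let $H$ have an even number $\nu$ of vertices, with $n/K^2\le\nu\le n$. In $\tilde O(n^2)$ time, with high probability, we can find one of the following:

- an $\Omega(1/\log^2n)$-balanced cut of size $O(w\log^2n)$;
- a spanning subgraph with $\tilde O(n\ell)$ edges and no $\frac1{20}$-balanced cut of size at most $2w$.

*Proof.* Let $c=\lfloor\nu/(1000\rho w)\rfloor\ge1$ and $\alpha=1/(1000\rho)$. For each bisection and each direction, compute a maximum flow from one half to the other, with unit supplies and demands and vertex capacity $c$.

Suppose its value is below $\nu/2-\alpha\nu$. A minimum cut removes a set $X$ of at most $\nu/c$ vertices. It leaves more than $\alpha\nu$ sources and more than $\alpha\nu$ sinks, with no path from the former to the latter in $H-X$. This gives the first outcome.

Otherwise decompose the flow into paths, and complete the resulting matching by at most $\alpha\nu$ fake arcs. Give the matching of the first direction to the player. At the end, return the union of all paths, which has $O(\rho c\nu)$ edges.

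The $2\rho$ directed matchings form a graph with equal in-degree and out-degree at each vertex. So for a $\frac1{20}$-balanced cut $(A,X,B)$ of the subgraph, at least $\nu/80$ matching arcs leave $A$. Each is fake or has a path that meets $X$. If $|X|\le2w$, there are at most $2\rho\alpha\nu+4\rho cw<\nu/80$ such arcs, a contradiction. ∎

*Proof of Lemma 3.1.* Maintain a list of pieces with no edge from a piece to an earlier one, starting with the single piece $V$. While some piece has more than $n/K^2$ vertices, we process it. If its size is odd, we make one of its vertices a unit. Otherwise we apply Lemma 5.2.

If we get a cut $(A,X,B)$, the vertices of $X$ become units, and the piece is replaced by $B$ followed by $A$. Both parts have $\Omega(n/(K^2\log^2n))$ vertices, so there are $\tilde O(K^2)$ cuts.

If we get a subgraph, we remove cycles from it by Lemma 5.1 until between $w/2$ and $w$ vertices are gone, and make these cycles units. Lemma 5.1 applies throughout, since a cut forbidden there would extend to a $\frac1{20}$-balanced cut of size at most $2w$. This case occurs $O(\ell)$ times.

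We obtain at most $n/\ell$ cycles and $\tilde O(K^2w)$ single vertices, in $\hat O(n^2\ell)$ time. Merging consecutive pieces greedily, up to size $n/K^2$, leaves $O(K^2)$ slabs. ∎
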